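\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]

\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vq}{\mathbf{q}}
\newcommand{\vn}{\mathbf{n}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\dz}{\,\mathrm{d}z}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Step}[1]{\medskip\noindent{\bf Step #1}\par\smallskip}

\title{Weak solutions to the Navier--Stokes--Fourier system\\ without radiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

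\maketitle

\begin{abstract}
We study the three-dimensional compressible Navier--Stokes--Fourier system with constant viscosities and with no radiative term in the equation of state. For large data, we construct global weak solutions that conserve the total energy and satisfy the entropy inequality. The result covers a monatomic gas with degenerate pressure $\vr^{5/3}$, as well as Boyle's law supplemented by a cold pressure. The temperature in the vacuum is selected by means of the thermal energy balance, and the entropy inequality is recovered afterwards from a chain rule.
\end{abstract}

\tableofcontents

\section{Introduction}

The density $\vr$, the velocity $\vu$ and the absolute temperature $\vt$ of a viscous, heat-conducting gas in a bounded domain $\Omega\subset\mathbb{R}^3$ obey the Navier--Stokes--Fourier system
\begin{align}
\partial_t\vr+\Div(\vr\vu)&=0, \label{i1}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p&=\Div\bS, \label{i2}\\
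\partial_t(\vr e)+\Div(\vr e\vu)+\Div\vq&=\bS:\nabla\vu-p\Div\vu. \label{i3}
\end{align}
Here $p(\vr,\vt)$ is the pressure, $e(\vr,\vt)$ the specific internal energy, $\bS$ the viscous stress and $\vq$ the heat flux. We take rigid, insulating walls,
\begin{equation}\label{i4}
\vu|_{\partial\Omega}=0,\qquad \vq\cdot\vn|_{\partial\Omega}=0,
\end{equation}
so that the total energy $\int_\Omega(\frac12\vr|\vu|^2+\vr e)$ is formally constant. The specific entropy $s(\vr,\vt)$ is given by Gibbs' relation
\begin{equation}\label{i5}
\vt\,Ds=De+p\,D(1/\vr).
\end{equation}
For smooth solutions, (\ref{i3}) is equivalent to the equality case of
\begin{equation}\label{i6}
\partial_t(\vr s)+\Div(\vr s\vu)+\Div\frac{\vq}{\vt}\ \ge\ \frac1\vt\Big(\bS:\nabla\vu-\frac{\vq\cdot\nabla\vt}{\vt}\Big).
\end{equation}

Our aim is to construct global weak solutions satisfying (\ref{i6}) in the following setting.
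\begin{itemize}
\item There is no radiation. The pressure and the heat capacity per unit volume vanish together with the density.
\item The laws of Newton and Fourier hold,
\begin{equation}\label{i7}
\bS=\mu\Big(\nabla\vu+\nabla^t\vu-\frac23\Div\vu\,\mathbb{I}\Big)+\eta\Div\vu\,\mathbb{I},\qquad \vq=-\kappa(\vt)\nabla\vt,
\end{equation}
with constants $\mu>0$, $\eta\ge0$.
\end{itemize}

\begin{Remark}\rm
Weak solutions may contain vacuum. There the equation for $\vt$ has no time derivative, and approximate temperatures may oscillate in time. For a general $\kappa$, inequality (\ref{i6}) lacks the convexity needed to survive such oscillations. This is the difficulty addressed below.
\end{Remark}

Two large-data theories for (\ref{i1})--(\ref{i7}) have grown out of the work of Lions \cite{L} and of Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} on barotropic flows. The first, due to Feireisl \cite{F}, needs no radiation. It treats pressures that are affine in $\vt$ and replaces (\ref{i3}) by a thermal energy inequality; see also \cite{FKN}. It does not provide (\ref{i6}), and therefore does not provide the relative energy inequality of \cite{FN12}; compare the discussion in \cite{FLSY}. The second, due to Feireisl and Novotn\'y \cite{FN}, is built on (\ref{i6}) and allows general equations of state. It depends on a radiative pressure $\frac a3\vt^4$, $a>0$, whose entropy controls the time oscillations of $\vt$ in the vacuum, a device going back to Ducomet and Feireisl \cite{DF}. The extensions \cite{FN21,FNS,JJN} retain this term. Bresch and Desjardins \cite{BD} treat a different model, with density-dependent viscosities and a pressure singular at the vacuum. Existence without the radiative pressure is described as an outstanding open problem by Faile, Lacroix-Violet and Vasseur \cite{FLV}.

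We solve this problem for constant viscosities. The starting point is an idea of Feireisl, Novotn\'y and Sun \cite{FNS}: the thermal energy balance can be kept alongside the entropy inequality, and it controls $\bS:\nabla\vu$ without the weight $1/\vt$. In \cite{FNS} this balance is integrated over $\Omega$ and compensates for degenerate viscosities. We use it also in a local, truncated form. In the vacuum that form is linear in the Kirchhoff transform of the temperature, so it passes to weak limits. As in \cite{F}, the temperature in the vacuum is then defined by averaging the Kirchhoff transform. The new step is to prove the entropy inequality for this averaged temperature \emph{after} the limit has been taken.

The hypotheses are listed in Section~\ref{P}. In Section~\ref{g} we state the main result, Theorem~\ref{T}, and pass to the limit in an approximate problem. The temperature in the vacuum is constructed in Section~\ref{v}, and the entropy inequality is proved in Section~\ref{s}.

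\section{Preliminaries, hypotheses}\label{P}

We write $Q=(0,T)\times\Omega$, $D_t=\partial_t+\vu\cdot\nabla$ and $T_\lambda(z)=\min\{z,\lambda\}$. The space $L^p(0,T;X(\Omega))$ is abbreviated to $L^pX$, and $H^1=W^{1,2}$. The symbol $\lesssim$ means inequality up to a constant that is independent of the approximation parameters. A bar denotes a weak limit.

\subsection{Constitutive relations}

Let $p,e,s\in C^\infty((0,\infty)^2)$ satisfy (\ref{i5}), and put
\[
C=\vr\,\partial_\vt e,\qquad \pi=\partial_\vt p .
\]
We assume that, for some $\gamma>3/2$ and $\omega\ge0$,
\begin{gather}
\partial_\vr p\gtrsim\vr^{\gamma-1},\qquad C>0, \label{P1}\\
C+|\pi|\lesssim\min\big\{\vr,\ (1+\vr)^{\gamma/3}(1+\vt)^\omega\big\}, \label{P2}\\
|\partial_\vr C|\lesssim1,\qquad \int_0^\infty|\partial^2_\vr C(\vr,z)|\dz\lesssim\vr^{\gamma-2}. \label{P3}
\end{gather}
By (\ref{P2}), the pressure and the energy split into cold and thermal parts,
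\[
p=p_c(\vr)+p_T,\quad \vr e=P(\vr)+E,\qquad p_T=\int_0^\vt\pi(\vr,z)\dz,\quad E=\int_0^\vt C(\vr,z)\dz .
\]
We require
\begin{equation}\label{P4}
p_c\in C^\infty(0,\infty),\quad 0\le p_c\lesssim\vr+\vr^\gamma,\qquad \lim_{\vt\to\infty}E(\vr,\vt)=\infty\ \text{ for all }\vr>0 .
\end{equation}
At low temperatures, the gas either is classical or obeys the Third law. That is, one of the following holds:
\begin{align}
&C\gtrsim\vr\quad\text{for }\vt\le1; \label{P5}\\
&s(\vr,\vt)\to0\ \text{ and }\ \pi(\vr,\vt)\to0\quad\text{as }\vt\to0,\ \text{for all }\vr>0. \label{P6}
\end{align}

Gibbs' relation gives
\begin{equation}\label{P7}
\vr P'-P=p_c,\qquad E-\vr\,\partial_\vr E=\vt\pi-p_T,\qquad \vr\,\partial_\vt s=\frac C\vt,\qquad \vr^2\partial_\vr s=-\pi .
\end{equation}
In particular, $P''\gtrsim\vr^{\gamma-2}$ and
\begin{equation}\label{P8}
|s(\vr,\vt)|\lesssim1+|\log\vr|+|\log\vt| .
\end{equation}
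The functions $p$, $\vr e$, $\vr s$, $C$, $\pi$ are extended by zero to $\vr=0$.

\subsection{Heat conductivity}

We assume $\kappa\in C^\infty[0,\infty)$ and
\begin{equation}\label{P9}
(1+\vt)^\alpha\lesssim\kappa(\vt)\lesssim(1+\vt)^\alpha,\qquad \alpha>1+2\omega .
\end{equation}

\begin{Remark}\label{Rex}\rm
Here are the two main examples.

(a) \emph{Boyle's law.} Take $p=\vr^\gamma+\vr\vt$ and $e=\vr^{\gamma-1}/(\gamma-1)+c_v\vt$, with $c_v>0$ and $\gamma\ge3$. Then $\omega=0$, (\ref{P5}) holds, and every $\alpha>1$ is admissible. The theory in \cite{F} requires $\alpha\ge2$.

(b) \emph{The monatomic gas of \cite{FN}, with $a=0$.} Take $p=\frac23\vr e=\vt^{5/2}\mathcal{P}(Z)$, $Z=\vr\vt^{-3/2}$. Here $\mathcal{P}$ is smooth on $[0,\infty)$, $\mathcal{P}(0)=0$, $\mathcal{P}'>0$, and $Z^{-5/3}\mathcal{P}$ has a positive limit at infinity. With $G=\frac53\mathcal{P}-Z\mathcal{P}'$ we have $C=\frac32\pi=\frac94\vt^{3/2}G(Z)$. Suppose that
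\[
0<G\lesssim\min\{Z,Z^{5/9}\},\qquad |G'|\lesssim1,\qquad \int_0^\infty|G''|Z^{-2/3}\,\mathrm{d}Z<\infty .
\]
Then (\ref{P1})--(\ref{P4}) and (\ref{P6}) hold with $\gamma=5/3$, $\omega=2/3$, for a suitable normalization of $s$. Every $\alpha>7/3$ is admissible, including the value $\alpha=3$ used in \cite{FN}. These conditions allow the behaviour $G\sim Z^{1/3}$ of a degenerate Fermi gas. An explicit example is $\mathcal{P}=Z(1+Z^2)^{1/3}$.
\end{Remark}

\subsection{Truncated thermal quantities}

For $h\in C^1[0,\infty)$ we set
\[
E_h=\int_0^\vt h(z)C(\vr,z)\dz,\qquad B_h=\int_0^\vt(zh(z))'\,\pi(\vr,z)\dz,\qquad K_h=\int_0^\vt h(z)\kappa(z)\dz .
\]
For $h\equiv1$ these are $E$, $p_T$ and the Kirchhoff transform $K$. Integration by parts in (\ref{P7}) gives
\begin{equation}\label{P10}
E_h-\vr\,\partial_\vr E_h=\vt h(\vt)\pi-B_h .
\end{equation}

Let $\cH$ be the set of non-negative, non-increasing $h\in C^1[0,\infty)$ with compact support. For such $h$,
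\begin{equation}\label{P11}
E_h+|B_h|\le c(h)\min\{\vr,(1+\vr)^{\gamma/3}\}.
\end{equation}
Fix $\zeta\in\cH$ with $\zeta=1$ on $[0,1]$, $\zeta>0$ on $[0,2)$ and $\zeta=0$ on $[2,\infty)$. We put $h_k(z)=\zeta(z/k)$, and write $E_k$, $B_k$, $K_k$ for the corresponding functions.

\section{Existence theory}\label{g}

The initial data satisfy
\begin{equation}\label{g1}
0\le\vr_0\in L^\gamma(\Omega),\quad \int_\Omega\vr_0>0,\quad \vr_0|\vu_0|^2\in L^1(\Omega),\quad \log\vt_0\in L^\infty(\Omega).
\end{equation}

\subsection{Weak solutions}\label{WS}

We use the definition of \cite[Chapter 2]{FN}. Scalar test functions $\varphi$ belong to $C^1_c([0,T)\times\Ov\Omega)$.

\subsubsection{Equation of continuity}

The density is a renormalized solution in the sense of DiPerna and Lions:
\begin{equation}\label{g2}
\int_Q\Big(b(\vr)D_t\varphi+\big(b(\vr)-\vr b'(\vr)\big)\varphi\Div\vu\Big)+\int_\Omega b(\vr_0)\varphi(0)=0
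\end{equation}
for all $\varphi$ and all $b\in C^1[0,\infty)$ that are affine for large $\vr$.

If $\vr\in L^\infty L^\gamma$ and $\vu\in L^2H^1_0$, then (\ref{g2}) extends to every $b\in C^1(0,\infty)$, with $b(0)=0$, such that
\begin{equation}\label{g3}
|\vr b'-b|\lesssim\min\{\vr,(1+\vr)^{\gamma/3}\}.
\end{equation}
To see this, cut off $\vr b'-b$ near $0$ and $\infty$, keeping $b(1)$ fixed. The resulting functions are $O(\vr+\vr|\log\vr|)$ uniformly, so dominated convergence applies.

\subsubsection{Momentum balance}

For all $\vw\in C^1_c([0,T)\times\Omega;\mathbb{R}^3)$,
\begin{equation}\label{g4}
\int_Q\Big(\vr\vu\cdot\partial_t\vw+\vr\vu\otimes\vu:\nabla\vw+p(\vr,\vt)\Div\vw-\bS:\nabla\vw\Big)+\int_\Omega\vr_0\vu_0\cdot\vw(0)=0 .
\end{equation}

\subsubsection{Energy and entropy balance}

For almost all $t\in(0,T)$,
\begin{equation}\label{g5}
\int_\Omega\Big(\frac12\vr|\vu|^2+\vr e(\vr,\vt)\Big)(t)=\int_\Omega\Big(\frac12\vr_0|\vu_0|^2+\vr_0e(\vr_0,\vt_0)\Big).
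\end{equation}
For all $\varphi\ge0$,
\begin{equation}\label{g6}
\int_Q\Big(\vr sD_t\varphi-\frac{\kappa(\vt)\nabla\vt}{\vt}\cdot\nabla\varphi+\Big(\frac{\bS:\nabla\vu}{\vt}+\frac{\kappa(\vt)|\nabla\vt|^2}{\vt^2}\Big)\varphi\Big)+\int_\Omega\vr_0s(\vr_0,\vt_0)\varphi(0)\le0 .
\end{equation}

Our solutions will also satisfy a local thermal energy balance. Define
\[
\cT_h[\vt;\varphi]=\int_Q\Big(E_h(\vr,\vt)D_t\varphi-B_h(\vr,\vt)\varphi\Div\vu-\nabla K_h(\vt)\cdot\nabla\varphi\Big)+\int_\Omega E_h(\vr_0,\vt_0)\varphi(0).
\]
The balance reads
\begin{equation}\label{g7}
\cT_h[\vt;\varphi]+\int_Q\Big(h(\vt)\,\bS:\nabla\vu+|h'(\vt)|\kappa(\vt)|\nabla\vt|^2\Big)\varphi\le0\qquad(h\in\cH,\ \varphi\ge0).
\end{equation}

\subsection{Global weak solutions}

\begin{Theorem}\label{T}
Let $\Omega\subset\mathbb{R}^3$ be a bounded smooth domain and let $T>0$. Assume (\ref{i5}), (\ref{i7}), (\ref{P1})--(\ref{P4}), (\ref{P9}), and one of (\ref{P5}), (\ref{P6}).

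Then, for any data (\ref{g1}), there is a weak solution $[\vr,\vu,\vt]$ satisfying (\ref{g2}), (\ref{g4}), (\ref{g5}), the entropy inequality (\ref{g6}) and the thermal energy balance (\ref{g7}). It belongs to the class
\begin{gather*}
0\le\vr\in C_{\rm weak}([0,T];L^\gamma(\Omega)),\qquad \vu\in L^2H^1_0,\qquad \vr|\vu|^2,\ \vr e,\ \vr s\in L^\infty L^1,\\
\vt>0\ \text{a.e. in }Q,\qquad \log\vt,\ (1+\vt)^{r/2}\in L^2H^1\quad\text{for all }0<r<\alpha+1 .
\end{gather*}
\end{Theorem}

The temperature is a single function on all of $Q$, and the constitutive relations hold in the vacuum as well. The proof occupies the rest of the paper.

\subsubsection{Approximate problem}

We use the three-level scheme of \cite{FNP,F,FN}. Fix $\beta>\max\{4,2\gamma\}$. For $0<\ep\le\delta\le1$ put
\[
p_\delta=\delta(\vr^2+\vr^\beta),\qquad P_\delta=P+\delta\vr^2+\frac{\delta}{\beta-1}\vr^\beta .
\]
Choose smooth data with $\vr_{0,\delta}>0$, with $\log\vt_{0,\delta}$ uniformly bounded, and with $\nabla\vr_{0,\delta}\cdot\vn=\nabla\vt_{0,\delta}\cdot\vn=0$ on $\partial\Omega$. As $\delta\to0$, we require
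\[
\vr_{0,\delta}\to\vr_0\ \text{in }L^\gamma,\quad p_\delta(\vr_{0,\delta})\to0\ \text{in }L^1,\quad \sqrt{\vr_{0,\delta}}\,\vu_{0,\delta}\to\sqrt{\vr_0}\,\vu_0\ \text{in }L^2,\quad \vt_{0,\delta}\to\vt_0\ \text{a.e.}
\]
Let $X_N\subset C_c^\infty(\Omega;\mathbb{R}^3)$ be increasing finite-dimensional spaces whose union is $C^1$-dense. We seek $\vu(t)\in X_N$, and $\vr$, $\vt$ with homogeneous Neumann conditions, such that for all $\vw\in X_N$
\begin{gather}
\partial_t\vr+\Div(\vr\vu)=\ep\Delta\vr, \label{a1}\\
\frac{\mathrm d}{\mathrm dt}\int_\Omega\vr\vu\cdot\vw=\int_\Omega\Big((\vr\vu\otimes\vu-\bS):\nabla\vw+(p+p_\delta)\Div\vw-\ep(\nabla\vr\cdot\nabla)\vu\cdot\vw\Big), \label{a2}\\
\partial_t(\delta\vt+E)+\Div(E\vu)+p_T\Div\vu-\Delta K(\vt)=F:=\bS:\nabla\vu+\ep P_\delta''(\vr)|\nabla\vr|^2 . \label{a3}
\end{gather}
Testing (\ref{a2}) with $\vu$ and (\ref{a1}) with $P_\delta'(\vr)$, and integrating (\ref{a3}), we get
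\begin{equation}\label{a4}
\frac{\mathrm d}{\mathrm dt}\int_\Omega\Big(\frac12\vr|\vu|^2+P_\delta(\vr)+E+\delta\vt\Big)=0 .
\end{equation}

For $\vu\in W^{1,\infty}(0,T;X_N)$, equation (\ref{a1}) has a unique classical solution, which is bounded away from zero. By (\ref{P7}), equation (\ref{a3}) takes the form
\begin{equation}\label{a5}
(\delta+C)\partial_t\vt+C\vu\cdot\nabla\vt-\Delta K(\vt)+\vt\pi\Div\vu+\ep\,\partial_\vr E\,\Delta\vr=F .
\end{equation}
The last two terms on the left are $O(\vt)$, and $F$ is bounded and non-negative. Comparison with functions of $t$ alone therefore confines $\vt$ to a compact subset of $(0,\infty)$. The quasilinear parabolic theory \cite[Chapter V]{LSU} then gives a unique classical solution.

Schauder's fixed point theorem yields a local solution of (\ref{a1})--(\ref{a3}), as in \cite[Section 3.4]{FN}. It extends to $[0,T]$. Indeed, (\ref{a4}) bounds $\vu$ in $L^\infty(0,T;X_N)$ and the pressure in $L^\infty L^1$, and hence also bounds $\partial_t\vu$; see Step~1 below and \cite[Section 3.4]{FN}.

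Multiplying (\ref{a5}) by $h(\vt)$ and using (\ref{P10}), we find
\begin{equation}\label{a6}
\partial_t(\delta H+E_h)+\Div(E_h\vu)+B_h\Div\vu-\Delta K_h=hF-h'\kappa|\nabla\vt|^2+\ep Z_h\Delta\vr ,
\end{equation}
where
\[
H=\int_0^\vt h(z)\dz,\qquad Z_h=\int_0^\vt\big(h(z)-h(\vt)\big)\partial_\vr C(\vr,z)\dz .
\]
If $0\le h\le1$ is non-increasing, then (\ref{P3}) gives
\begin{equation}\label{a7}
|Z_h|\lesssim H,\qquad |\nabla Z_h|\lesssim\vr^{\gamma-2}|\nabla\vr|+\vt|h'(\vt)||\nabla\vt| .
\end{equation}

\subsubsection{Uniform bounds}

\Step{1: Energy estimates}

Conservation of mass and (\ref{a4}) give
\begin{equation}\label{b1}
\sup_t\int_\Omega\big(\vr|\vu|^2+\vr^\gamma+p_\delta(\vr)+E+\delta\vt\big)\lesssim1 .
\end{equation}
The mass is bounded below, so there are $0<\underline\vr<\Ov\vr$ such that the measure of $\{\underline\vr\le\vr(t)\le\Ov\vr\}$ is bounded below. By monotonicity in $\vt$, the limit in (\ref{P4}) is uniform on $[\underline\vr,\Ov\vr]$. Hence, for some $\Ov\vt$ and all $t$,
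\begin{equation}\label{b2}
\big|\{\underline\vr\le\vr(t)\le\Ov\vr,\ \vt(t)\le\Ov\vt\}\big|\gtrsim1 .
\end{equation}

\Step{2: Dissipation estimates}

Fix $\sigma\in(0,1)$ such that $r=\alpha+1-\sigma>2+2\omega$, and put
\[
X=1+\int_Q|\nabla(1+\vt)^{r/2}|^2,\qquad Y=\int_QF,\qquad \Lambda=(1+\vr)^{\gamma/3}(1+\vt)^{1+\omega}.
\]
By (\ref{b2}), the inequalities of Poincar\'e and Sobolev, and (\ref{b1}),
\[
\|\Lambda\|_{L^2(Q)}^2\lesssim\int_0^T\|(1+\vt)^{1+\omega}\|_{L^6}^2\lesssim X^m,\qquad m=\frac{2+2\omega}{r}<1 .
\]
Following \cite{FNS}, we integrate the thermal energy balance (\ref{a3}) over $Q$. Since $|p_T|\lesssim\Lambda$ and $\|\nabla\vu\|^2_{L^2(Q)}\lesssim Y$, this gives $Y\lesssim1+X^{m/2}Y^{1/2}$. Thus $Y\lesssim X^m$.

Next, integrate (\ref{a6}) with $h=(1+z)^{-\sigma}$. We have $|B_h|\lesssim\Lambda$ and $P_\delta''\gtrsim\vr^{\gamma-2}+\delta$. Using (\ref{a7}) and $r>2$, we obtain
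\[
X\lesssim1+X^{m/2}Y^{1/2}+Y+\sqrt{\ep/\delta}\;Y^{1/2}X^{1/2}\lesssim X^{(1+m)/2}.
\]
Consequently,
\begin{equation}\label{b3}
\|\vu\|_{L^2H^1}+\|\vt\|_{L^2H^1}+\|\Lambda\|_{L^2(Q)}+\ep\int_Q(\vr^{\gamma-2}+\delta+\delta\vr^{\beta-2})|\nabla\vr|^2\lesssim1 .
\end{equation}

\Step{3: Truncated thermal inequalities}

Take $h=h_k$ in (\ref{a6}), test with $\varphi\ge0$, and discard two non-negative terms. With the approximate data in $\cT_{h_k}$, and with $H_k'=h_k$, we get
\begin{multline}\label{b4}
\cT_{h_k}[\vt;\varphi]+\delta\int_QH_k(\vt)\partial_t\varphi+\delta\int_\Omega H_k(\vt_{0,\delta})\varphi(0)+\int_Qh_k(\vt)\,\bS:\nabla\vu\,\varphi\\
\le c(k)\big(R+\sqrt{\ep/\delta}\big)\sup_Q\Big(\frac{\varphi}{T-t}+|\nabla\varphi|\Big).
\end{multline}
Here we have used (\ref{a7}) and (\ref{b3}), and $R=\ep\int_Q(T-t)\vr^{\gamma-2}|\nabla\vr|^2\lesssim1$. Testing (\ref{a1}) with $\gamma(T-t)\vr^{\gamma-1}$ gives
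\begin{equation}\label{b5}
\gamma(\gamma-1)R=T\int_\Omega\vr_{0,\delta}^\gamma-\int_Q\vr^\gamma-(\gamma-1)\int_Q(T-t)\vr^\gamma\Div\vu .
\end{equation}

\subsubsection{Passage to the limit}\label{lim}

We perform three limits in turn:
\[
\text{(I) }N\to\infty,\qquad\text{(II) }\ep\to0,\qquad\text{(III) }\delta\to0 .
\]
In each, $[\vr_n,\vu_n,\vt_n]$ denotes the sequence under consideration, and we pass to subsequences without comment. The bounds (\ref{b1}), (\ref{b3}) are inherited from one level to the next.

For the mechanical part we quote the standard theory. It is proved in \cite[Sections 2--4]{FNP} for $q_n=0$, and in \cite[Chapters 6, 7]{F} with a thermal pressure. The latter enters only through its $L^2$ bound and through (\ref{c1}).

\begin{Proposition}\label{Pm}
In any of the limits (I)--(III), let $[\vr_n,\vu_n]$ solve the continuity and momentum equations of that level, the former in the renormalized sense when $\ep=0$. Let the pressure be $p_c(\vr_n)+p_\delta(\vr_n)+q_n$, with $q_n$ bounded in $L^2(Q)$. Assume the bounds on $\vr_n$, $\vu_n$ in (\ref{b1}), (\ref{b3}). Then the following hold.

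(a) The sequence $\vr_n^\gamma+p_\delta(\vr_n)$ is bounded in $L^\nu(Q)$ for some $\nu>1$. In (III), $p_\delta(\vr_n)\to0$ in $L^1(Q)$.

(b) We have $\vr_n\to\vr$ in $C_{\rm weak}([0,T];L^\gamma)$, $\vu_n\rightharpoonup\vu$ in $L^2H^1_0$, and $\vr_n\vu_n\otimes\vu_n\rightharpoonup\vr\vu\otimes\vu$ in $L^1(Q)$. The pair $[\vr,\vu]$ solves the equations of the next level, with the pressure replaced by its weak limit.

(c) In (I), $\vr_n\to\vr$ in $L^1(Q)$. The same is true in (II) and (III), and $\vr$ is a renormalized solution, provided that for some $c>0$
\begin{equation}\label{c1}
\Ov{(p_c(\vr)+q)\,b(\vr)}-\Ov{p_c(\vr)+q}\;\,\Ov{b(\vr)}\ \ge\ c\,\Big(\Ov{\vr^\gamma b(\vr)}-\Ov{\vr^\gamma}\;\Ov{b(\vr)}\Big)
\end{equation}
for all bounded, continuous, non-decreasing $b$ and, in (II), also for $b(\vr)=\vr$.
\end{Proposition}

We apply this with $q_n=p_T(\vr_n,\vt_n)$. The next lemma adapts the Young measure argument of \cite[Section 3.6]{FN}.

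\begin{Lemma}\label{Lt}
Suppose that the sequence satisfies (\ref{b4}). Then the Young measure of $[\vr_n,\vt_n]$ is a product $\nu^\vr\otimes\nu^\vt$. In (I) and (II), $\nu^\vt$ is a Dirac mass almost everywhere in $Q$. In (III), it is a Dirac mass almost everywhere in $Q_+=\{\vr>0\}$.
\end{Lemma}

\noindent{\bf Proof.}
By (\ref{P11}), $a_n=\delta H_k(\vt_n)+E_k(\vr_n,\vt_n)$ is bounded in $L^\infty L^3$. Take $\varphi=\chi(t)\psi(x)$ in (\ref{b4}), with $\psi\ge0$ fixed. On each interval $(0,T')$, $T'<T$, the derivative of $t\mapsto\int_\Omega a_n\psi$ is then bounded below by a measure of uniformly bounded mass. These functions are bounded, so they are bounded in $BV(0,T')$.

By Helly's theorem, $a_n(t)$ converges weakly in $L^3(\Omega)$ for almost every $t$. Hence $a_n$ converges strongly in $L^2(0,T;(H^1)^*)$. The same holds for $b(\vr_n)$, $b\in C_c^\infty[0,\infty)$, by the continuity equation and (\ref{b3}). Since $\vt_n$ is bounded in $L^2H^1$, we get
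\[
\Ov{b(\vr)g(\vt)}=\Ov{b(\vr)}\;\Ov{g(\vt)},\qquad \Ov{a\,g(\vt)}=\Ov a\;\Ov{g(\vt)}
\]
for every bounded Lipschitz function $g$. The first identity gives the product structure.

Put $A(z)=\delta H_k(z)+\int E_k(y,z)\,\mathrm d\nu^\vr(y)$, with $\delta=0$ in (III). The second identity, with $g=T_k$, becomes
\[
\iint\big(A(z)-A(z')\big)\big(T_k(z)-T_k(z')\big)\,\mathrm d\nu^\vt(z)\,\mathrm d\nu^\vt(z')=0 .
\]
The function $A$ is non-decreasing. It is strictly increasing on $[0,k]$ if $\delta>0$ or $\vr>0$. In these cases $T_k$ is constant $\nu^\vt$-almost everywhere. As $k$ is arbitrary, the lemma follows. \hfill$\Box$

\medskip

Where $\nu^\vt$ is a Dirac mass, denote its location by $\vt$. By (\ref{P1}), the function $y\mapsto p(y,\vt)-cy^\gamma$ is non-decreasing for some $c>0$. Its $\nu^\vr$-covariance with a non-decreasing $b$ is therefore non-negative, which is (\ref{c1}). Where $\vr=0$, the measure $\nu^\vr$ is concentrated at $0$ and both sides of (\ref{c1}) vanish. Thus $\vr_n\to\vr$ in $L^1(Q)$ in all three limits.

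In (I) and (II) we also have $\vt_n\to\vt$ almost everywhere. This identifies the pressure, and it allows us to pass to the limit in (\ref{a4}), (\ref{b4}) and (\ref{b5}). For the viscous term in (\ref{b4}) we use weak lower semicontinuity. For (\ref{b5}) we use that $\vr_n^\gamma$ converges strongly in $L^2(Q)$, because $\beta>2\gamma$. After limit (II), the right-hand side of (\ref{b5}) is zero, since the renormalized continuity equation holds with $b=\vr^\gamma$ at that level. Hence the sequence in (III) satisfies (\ref{b4}) with right-hand side zero.

In (III), the temperature $\vt$ is so far defined only on $Q_+$, where $\vt_n\to\vt$ almost everywhere. On $Q\setminus Q_+$, the quantities $p_T$, $E$, $E_k$, $B_k$ evaluated at $[\vr_n,\vt_n]$ tend to zero in measure, by (\ref{P2}). Together with (\ref{b3}) and Proposition~\ref{Pm}, this proves (\ref{g2}), (\ref{g4}) and (\ref{g5}), \emph{whatever finite values we give to $\vt$ in the vacuum}. Moreover,
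\begin{equation}\label{c2}
E(\vr,\vt)\in L^\infty L^1,\qquad 1_{Q_+}(1+\vr)^{\gamma/3}(1+\vt)^{1+\omega}\in L^2(Q),
\end{equation}
and (\ref{b2}) holds for almost every $t$, by the same argument as before.

\section{The temperature in the vacuum}\label{v}

We now extend $\vt$ to $Q$ in such a way that (\ref{g7}) holds.

\subsection{A chain rule}

The main tool shows that one truncated thermal inequality, with no gradient term, implies all the renormalized ones below the level of truncation.

\begin{Proposition}\label{Pc}
Let $\vr\in L^\infty L^\gamma$ and $\vu\in L^2H^1_0$ satisfy (\ref{g2}), and let $f\in L^1(Q)$. Let $\Theta:Q\to[0,2k]$ be measurable, with $K_k(\Theta)\in L^2H^1$. Suppose that
\begin{equation}\label{v1}
\cT_{h_k}[\Theta;\varphi]+\int_Qf\varphi\le0\qquad\text{for all }\varphi\ge0 .
\end{equation}
Then $T_k(\Theta)\in L^2H^1$. For every $h\in\cH$ supported in $[0,k]$ and every $\varphi\ge0$,
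\begin{equation}\label{v2}
\cT_h[\Theta;\varphi]+\int_Q\Big(h(\Theta)f+|h'(\Theta)|\kappa(\Theta)|\nabla T_k(\Theta)|^2\Big)\varphi\le0 .
\end{equation}
\end{Proposition}

Formally, one tests (\ref{v1}) with $\varphi h(\Theta)$. However, nothing is known about $\partial_t\Theta$ in the vacuum. We use the exponential time regularization of Landes \cite{La}, run backwards in time, together with a monotonicity argument in the spirit of Alt and Luckhaus \cite{AL}.

\Step{1: The test function}

The function $\tau=T_k(\Theta)=K^{-1}\big(\min\{K_k(\Theta),K(k)\}\big)$ belongs to $L^2H^1$. Extend it by zero to $t>T$. For $\ell>0$ put
\[
v(t)=\frac1\ell\int_t^\infty \exp\Big(\frac{t-t'}{\ell}\Big)\tau(t')\,\mathrm dt' .
\]
Then
\begin{equation}\label{v3}
0\le v\le k,\qquad \partial_tv=\frac{v-\tau}{\ell},\qquad v\to\tau\ \text{in }L^2H^1\ \text{as }\ell\to0 .
\end{equation}
Write $A(z)=E_k(\vr,z)$. This is non-decreasing in $z$ and equals $E(\vr,z)$ for $z\le k$. By (\ref{P11}),
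\begin{equation}\label{v4}
\sup_zA(z)\,|\vu|\le c(k)(1+\vr)^{\gamma/3}|\vu|\in L^2(Q),
\end{equation}
since $\vr^{\gamma/3}\in L^\infty L^3$ and $\vu\in L^2L^6$. By density, (\ref{v1}) therefore holds for bounded non-negative test functions with bounded time derivative and with gradient in $L^2(Q)$, which vanish near $t=T$. We take $\psi=\varphi h(v)$, and expand
\begin{multline}\label{v5}
A(\Theta)D_t\psi=A(\Theta)h(v)D_t\varphi+\varphi h'(v)A(v)D_tv\\
+\varphi h'(v)\big(A(\Theta)-A(v)\big)\partial_tv+\varphi h'(v)\big(A(\Theta)-A(v)\big)\vu\cdot\nabla v .
\end{multline}
We have $(A(\Theta)-A(v))(v-\tau)\le0$, both for $\Theta\le k$ and for $\Theta>k$. As $h'\le0$, the third term on the right is non-negative by (\ref{v3}). It may therefore be discarded in (\ref{v1}).

\Step{2: The transport identity}

Let $\Gamma(\vr,v)=\int_0^vE(\vr,z)h'(z)\dz$. We claim that
\begin{equation}\label{v6}
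\int_Q\Big(\Gamma D_t\varphi+\varphi h'(v)A(v)D_tv+(\Gamma-\vr\,\partial_\vr\Gamma)\varphi\Div\vu\Big)+\int_\Omega\Gamma(\vr_0,v(0))\varphi(0)=0 .
\end{equation}
For fixed $z\in(0,k)$, the function $b=E(\cdot,z)$ satisfies (\ref{g3}), by (\ref{P7}). Let $\chi$ be a mollified Heaviside function. By (\ref{v4}), we may use $\varphi\chi(v-z)$ as a test function in (\ref{g2}). Multiply the result by $h'(z)$, integrate over $z\in(0,k)$, and let $\chi$ tend to the Heaviside function. Since $z\mapsto h'(z)E(\vr,z)$ is continuous and vanishes at $z=0$ and $z=k$, dominated convergence gives (\ref{v6}).

\Step{3: The limit $\ell\to0$}

Insert (\ref{v5}) into (\ref{v1}) and subtract (\ref{v6}). This yields
\begin{multline}\label{v7}
\int_Q\Big(\big[A(\Theta)h(v)-\Gamma\big]D_t\varphi-\big[B_k(\vr,\Theta)h(v)+\Gamma-\vr\,\partial_\vr\Gamma\big]\varphi\Div\vu-\nabla K_k(\Theta)\cdot\nabla\psi+f\psi\Big)\\
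+\int_Q\varphi h'(v)\big(A(\Theta)-A(v)\big)\vu\cdot\nabla v+\int_\Omega\big[E_k(\vr_0,\vt_0)h(v(0))-\Gamma(\vr_0,v(0))\big]\varphi(0)\le0 .
\end{multline}
Because $hh_k=h$, we have for all $y,z\ge0$
\begin{equation}\label{v8}
E_k(\vr,y)h(z)-\Gamma(\vr,z)-E_h(\vr,y)=\int_y^z\big(E_k(\vr,y)-E_k(\vr,z')\big)h'(z')\,\mathrm dz'\ \ge\ 0 .
\end{equation}
Indeed, both sides of the equality vanish at $z=y$ and have the same derivative in $z$. They also vanish at $z=T_k(y)$.

By (\ref{v8}), the last integral in (\ref{v7}) is at least $\int_\Omega E_h(\vr_0,\vt_0)\varphi(0)$, whatever the value of $v(0)$. Also by (\ref{v8}), the first bracket converges to $E_h(\vr,\Theta)$.

The integral containing $\vu\cdot\nabla v$ tends to zero. This follows from (\ref{v3}), (\ref{v4}) and the identity $h'(\tau)(A(\Theta)-A(\tau))=0$.

By (\ref{P7}), the second bracket converges to
\[
h(\tau)p_T(\vr,\tau)+\int_0^\tau h'(z)\big(z\pi-p_T\big)(\vr,z)\dz=\int_0^\tau(zh)'\pi\dz=B_h(\vr,\Theta).
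\]
Finally, $\nabla K_k(\Theta)\cdot\nabla\psi$ converges in $L^1(Q)$ to
\[
\nabla K_h(\Theta)\cdot\nabla\varphi+h'(\Theta)\kappa(\Theta)|\nabla\tau|^2\varphi .
\]
This gives (\ref{v2}) and proves Proposition~\ref{Pc}.

\subsection{Construction of the temperature}

We return to limit (III).

\Step{1: Averaging}

For $k\in\mathbb{N}$, define
\[
w_k=\Ov{K_k(\vt)}\in L^2H^1,\qquad f_k=\Ov{\min\{h_k(\vt)\,\bS:\nabla\vu,\ k\}},
\]
the weak limits being taken along $[\vt_n,\nabla\vu_n]$. Both sequences are non-negative and non-decreasing in $k$. Represent $f_k$ by the Young measure of $[\vt_n,\nabla\vu_n]$. Monotone convergence and Jensen's inequality for the convex quadratic form $\bS:\nabla\vu$ then give
\begin{equation}\label{v9}
\lim_{k\to\infty}f_k\ge\bS:\nabla\vu\quad\text{a.e. in }Q .
\end{equation}

Since $K_k$ is strictly increasing on $[0,2k]$ and constant afterwards, there is a unique $\Theta_k\in[0,2k]$ with $K_k(\Theta_k)=w_k$. On $Q_+$ we have $\Theta_k=T_{2k}(\vt)$. Elsewhere $E_k$ and $B_k$ vanish, whatever their second argument. Thus
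\[
E_k(\vr_n,\vt_n)\to E_k(\vr,\Theta_k),\qquad B_k(\vr_n,\vt_n)\to B_k(\vr,\Theta_k)\qquad\text{in }L^2(Q).
\]
The remaining flux in (\ref{b4}) is linear in $K_k(\vt_n)$. Hence the limit of (\ref{b4}) shows that $\Theta_k$ satisfies (\ref{v1}) with $f=f_k$. By Proposition~\ref{Pc}, it satisfies (\ref{v2}).

We now define, on the whole of $Q$,
\begin{equation}\label{v10}
\vt=K^{-1}\Big(\lim_{k\to\infty}w_k\Big)\in[0,\infty].
\end{equation}
On $Q_+$ this agrees with the previous definition. For every $\lambda$, we have $T_\lambda(\Theta_k)\to T_\lambda(\vt)$ almost everywhere.

\Step{2: Removing the truncation}

In (\ref{v2}), take $\varphi=\varphi(t)$ non-increasing and approaching $1_{[0,T)}$. By (\ref{c2}),
\begin{equation}\label{v11}
\int_Q|h'(\Theta_k)|\kappa(\Theta_k)|\nabla T_k(\Theta_k)|^2\lesssim\sup h+\sup|(zh)'|,
\end{equation}
uniformly in $k$ and $h$. Thus $T_\lambda(\Theta_k)$ is bounded in $L^2H^1$ for each $\lambda$.

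Fix $h$ and let $k\to\infty$ in (\ref{v2}). The functions $E_h(\vr,\Theta_k)$ and $B_h(\vr,\Theta_k)$ do not depend on $k$, and $\nabla K_h(\Theta_k)$ converges weakly in $L^2(Q)$. Fatou's lemma, (\ref{v9}) and weak lower semicontinuity give (\ref{g7}).

Estimate (\ref{v11}) also passes to the limit. Apply it with $h=(1+z)^{-\sigma}h_\lambda(z)$, $\sigma>0$. The right-hand side is bounded independently of $\lambda$. So $\nabla(1+T_\lambda(\vt))^{r/2}$ is bounded in $L^2(Q)$ for each $r=\alpha+1-\sigma>0$. By (\ref{b2}) and Poincar\'e's inequality, $\vt$ is finite almost everywhere and
\begin{equation}\label{v12}
(1+\vt)^{r/2}\in L^2H^1\qquad\text{for all }0<r<\alpha+1 .
\end{equation}

\section{The entropy inequality}\label{s}

It remains to deduce (\ref{g6}) from (\ref{g7}), and to show that $\vt>0$.

\Step{1: An approximate entropy}

Let $0<\xi<1$. Use (\ref{g7}) with $h_\lambda(z)/(z+\xi)$ and let $\lambda\to\infty$. The terms in $\cT_h$ converge by dominated convergence, thanks to (\ref{c2}) and to
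\[
(1+\vt)^{\alpha-1}|\nabla\vt|\lesssim(1+\vt)^{\alpha/2}|\nabla(1+\vt)^{\alpha/2}|\in L^1(Q).
\]
Fatou's lemma applies to the other terms. Hence (\ref{g7}) holds for $h=1/(z+\xi)$.

Add to it (\ref{g2}) with $b=\vr s(\vr,1)-E_h(\vr,1)$. By (\ref{P7}) and (\ref{P10}), this $b$ satisfies (\ref{g3}). Put
\[
\vr s_\xi=\vr s(\vr,1)+\int_1^\vt\frac{C(\vr,z)}{z+\xi}\dz,\qquad
R_\xi=\int_1^\vt\frac{\xi\,\pi(\vr,z)}{(z+\xi)^2}\dz-\frac{\xi\,\pi(\vr,1)}{1+\xi}.
\]
We obtain, for all $\varphi\ge0$,
\begin{multline}\label{s1}
\int_Q\Big(\vr s_\xi D_t\varphi-\frac{\kappa(\vt)\nabla\vt}{\vt+\xi}\cdot\nabla\varphi+\Big(\frac{\bS:\nabla\vu}{\vt+\xi}+\frac{\kappa(\vt)|\nabla\vt|^2}{(\vt+\xi)^2}-R_\xi\Div\vu\Big)\varphi\Big)\\
+\int_\Omega\vr_0s_\xi(\vr_0,\vt_0)\varphi(0)\le0 .
\end{multline}
By (\ref{P2}) and (\ref{c2}), $R_\xi$ is dominated by a fixed function in $L^2(Q)$. As $\xi\to0$, it tends to zero wherever $\vt>0$. Under (\ref{P6}) it tends to zero everywhere.

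For any $L\ge1$, splitting the integral in $\vr s_\xi$ at $z=L$ gives
\begin{equation}\label{s2}
\vr s_\xi\le c\,\vr\big(1+|\log\vr|+\log L\big)+\frac EL-1_{\{\vt<1\}}\int_\vt^1\frac{C(\vr,z)}{z+\xi}\dz .
\end{equation}
Taking $\varphi=\varphi(t)$ in (\ref{s1}), we conclude that, uniformly in $\xi$,
\begin{equation}\label{s3}
\int_Q\frac{\kappa(\vt)|\nabla\vt|^2}{(\vt+\xi)^2}+\operatorname*{ess\,sup}_t\int_{\{\vt(t)<1\}}\int_\vt^1\frac{C(\vr,z)}{z+\xi}\dz\lesssim1 .
\end{equation}

\Step{2: Positivity of the temperature}

We claim that there is $\underline\vt\in(0,1)$ such that
\begin{equation}\label{s4}
\big|\{\vt(t)\ge\underline\vt\}\big|\gtrsim1\qquad\text{for almost all }t .
\end{equation}

Under (\ref{P5}), estimate (\ref{s3}) bounds $\int_{\{\vt<1\}}\vr|\log\vt|$. For small $\underline\vt$, the set $\{\vt(t)\ge\underline\vt\}$ thus carries half of the mass. Since $\vr\in L^\infty L^\gamma$, this gives (\ref{s4}).

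Under (\ref{P6}), we have $s>0$ for $\vr,\vt>0$, and we set $s(\vr,0)=0$. Letting $\xi\to0$ in (\ref{s1}) with $\varphi=\varphi(t)$ gives
\[
\int_\Omega\vr s(t)\ge S_0:=\int_\Omega\vr_0s(\vr_0,\vt_0)>0\qquad\text{for almost all }t .
\]
As $\underline\vt\to0$, the function $\vr s(\vr,\underline\vt)$ decreases to zero, locally uniformly in $\vr\in(0,\infty)$. It is bounded by $c\,\vr(1+|\log\vr|)$. Since $\vr\in L^\infty L^\gamma$, the set $\{\vt(t)<\underline\vt\}$ contributes at most $S_0/2$ to the total entropy when $\underline\vt$ is small. Its complement contributes at least $S_0/2$. Now let $\xi\to0$ in (\ref{s2}), and fix $L$ so large that $\int_\Omega E/L\le S_0/4$. H\"older's inequality yields (\ref{s4}).

By (\ref{s3}), (\ref{s4}) and Poincar\'e's inequality, $\log(\vt+\xi)$ is bounded in $L^2H^1$. Therefore $\vt>0$ almost everywhere in $Q$, and $\log\vt\in L^2H^1$.

\Step{3: Conclusion}

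Let $\xi\to0$ in (\ref{s1}). We have $R_\xi\to0$ in $L^2(Q)$, and $\vr s_\xi\to\vr s$ almost everywhere. As in (\ref{P8}),
\[
|\vr s_\xi|(1+|\vu|)\lesssim\vr\big(1+|\log\vr|+|\log\vt|\big)(1+|\vu|).
\]
The right-hand side is integrable, because $\vr\in L^\infty L^\gamma$ with $\gamma>3/2$, while $\vu$ and $\log\vt$ belong to $L^2L^6$. The entropy flux is dominated by a multiple of
\[
|\nabla\log\vt|+(1+\vt)^{\alpha-1}|\nabla\vt|\in L^1(Q).
\]
The production terms converge monotonically. We arrive at (\ref{g6}).

Finally, (\ref{s2}) bounds the positive part of $\vr s$ in $L^\infty L^1$, and (\ref{g6}) bounds $\int_\Omega\vr s$ from below. Thus $\vr s\in L^\infty L^1$. Together with Section~\ref{lim} and (\ref{v12}), this completes the proof of Theorem~\ref{T}.

\begin{Remark}\rm
The theorem does not cover temperature-dependent viscosities. We have not shown that the approximate temperatures converge strongly in the vacuum, and so we cannot identify the weak limit of $\mu(\vt_n)\nabla\vu_n$ there. That case remains open. The exponent $\gamma/3$ in (\ref{P2}) is used in both (\ref{b3}) and (\ref{v4}); it is the reason for the restriction $\gamma\ge3$ in Remark~\ref{Rex}(a).
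\end{Remark}

\end{document}
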